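# Approximation schemes for two-dimensional knapsack in pseudo-polynomial and in parameterized time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a $(1+\varepsilon)$-approximation for two-dimensional geometric knapsack that runs in pseudo-polynomial time. It is a PTAS when the side lengths are polynomially bounded, where the best previous ratio was $4/3+\varepsilon$. For side lengths in binary, we give an approximation scheme parameterized by the number of packed items. Both results allow arbitrary rectangles and profits, with or without rotations.

## 1. Introduction

In two-dimensional knapsack (2DK) we are given a knapsack $[0,N_1]\times[0,N_2]$ and $n$ rectangular items with positive profits. All side lengths are positive integers. We seek an axis-parallel, non-overlapping packing of a subset of the items of maximum profit, denoted OPT. In the variant *with rotations*, items may be turned by $90^\circ$. Put $N=\max(N_1,N_2,2)$.

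### Previous results

* **Polynomial time.** Kar, Khan and Wiese [KKW] obtain ratio $13/7+\varepsilon$ without rotations, ratio $1.497+\varepsilon$ with rotations, and a PTAS for unit profits with rotations. For unit profits without rotations the best ratio is $558/325+\varepsilon$ [G+17].
* **Pseudo-polynomial time.** Gálvez, Grandoni, Khan, Ramírez-Romero and Wiese [G+21] obtain $4/3+\varepsilon$ in time $(nN)^{O_\varepsilon(1)}$. This is the best known ratio without rotations, even for unit profits, and also for general profits with rotations. They note that an approximation scheme with this running time is open. Adamaszek and Wiese [AW15] gave a quasi-polynomial scheme for quasi-polynomially bounded input.
* **Parameter $k$, the number of packed items.** Grandoni, Kratsch and Wiese [GKW] proved W[1]-hardness and gave a parameterized approximation scheme for unit profits with rotations. They left the case without rotations open. Mari, Picavet and Pilipczuk [MPP] solved it for unit profits when $N$ is polynomially bounded, every item is at least as wide as it is high, and the aspect ratio $\Delta$ of the knapsack is bounded. Their running time is $\Delta^{O(k)}(k+1/\varepsilon)^{O(k+1/\varepsilon^2)}(nN)^{O(1/\varepsilon^2)}$.

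### New results

Both theorems hold for arbitrary items, profits and knapsacks, with or without rotations. The algorithms are deterministic. We suppress a factor polynomial in the encoding length of the profits.

**Theorem 1.** For every $\varepsilon>0$, a packing of profit at least $(1-\varepsilon)\mathrm{OPT}$ can be computed in time $(nN)^{O_\varepsilon(1)}$.

**Theorem 2.** Let $\mathrm{OPT}_k$ be the largest profit of a packing of at most $k$ items. For every $\varepsilon>0$, a packing of at most $k$ items with profit at least $(1-\varepsilon)\mathrm{OPT}_k$ can be computed in time $2^{O(k)}(n\log N)^{O_\varepsilon(1)}$.

Theorem 1 removes from the theorem of [MPP] the dependence on $k$ and $\Delta$, the wideness assumption, and the restriction to unit profits. It settles the question in [G+21]. Theorem 2 settles the question of [GKW]. Our exponents are very large functions of $1/\varepsilon$. We do not obtain a PTAS for side lengths in binary.

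### Method

Section 4 rearranges a packing so that a constant number of lines stab all its pieces. By a theorem of [AW13], most of such a packing decomposes recursively into regions of constant complexity.

Section 5 cuts this decomposition into single pieces and $O(\log(nN))$ regions of low profit. Each region is repacked into constantly many boxes, apart from thin leftovers. The key step is to empty a few of the regions and store the leftovers of the others in them. This gives $O(\log(nN))$ boxes in total, whereas [AW15] uses $(\log N)^{O_\varepsilon(1)}$. Section 6 guesses the box sizes and places the boxes. Section 7 discretizes coordinates to prove Theorem 2.

Several ingredients come from earlier work:

* Guessing the sizes of logarithmically many boxes and placing them by dynamic programming is the plan of [G+21], which uses a counting idea of [CK].
* Colour coding combined with a geometric dynamic program appears in [G+21, MPP].
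* Lemma 5 is linear grouping [FL, KR].
* Lemma 6 is in the spirit of the structural lemma of [B+].
* The iterated grid in Proposition 9 follows [G+17].

## 2. Preliminaries

Let $1/\varepsilon$ be a large integer. It suffices to lose an $O(\varepsilon)$ fraction of the profit. The constants in $O(\varepsilon)$ and $2^{O(k)}$ are absolute. All other constants may depend, computably, on $\varepsilon$. We assume that every item fits in the knapsack.

*Disjoint* means having disjoint interiors. A rectangle *meets* a set if its interior intersects the set. A *level* is a $y$-coordinate, and we ignore the finitely many levels at which rectangles begin or end. The structural arguments use real coordinates and keep every item in its given orientation.

We use three standard facts.

* **(F1)** [CGJT] Rectangles of width at most $w\le a$, height at most $h\le b$, and total area at most $(a-w)(b-h)$ can be packed into an $a\times b$ rectangle in polynomial time. Hence, for any $a,b\le1$, from a family of rectangles of size at most $w\times h$ we can pack either all members or area at least $ab-w-h$.
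* **(F2)** [KK] If the configuration LP of a bin packing instance has a solution with $m\ge2$ bins, the instance fits into $m+O(\log^2m)$ bins. Configurations are arbitrary multisets of sizes that fit in a bin.
* **(F3)** [NSS] In time $2^{O(k)}n^{O(1)}$ one can list colourings of an $n$-set with $k$ colours such that every $k$-subset is coloured injectively by one of them.

A **$c$-region** is a union of cells of a grid with at most $c$ vertical and $c$ horizontal lines. A *horizontal run* of the region is a maximal sequence of consecutive cells of the region in one row. *Vertical runs* are defined likewise.

A family of disjoint sets is **$c$-separable** if its members are the leaves of a rooted binary tree whose nodes carry $c$-regions inside the knapsack, such that:

* the regions of two siblings are disjoint and lie in the region of their parent;
* the region of a leaf contains its member.

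A family of rectangles is **$c$-stabbed** if there are $c$ axis-parallel lines such that every member meets one of them.

**Monotone maps.** Let $\varphi,\psi$ be non-decreasing. Send each rectangle $[x,x']\times[y,y']$ to $[\varphi(x),\varphi(x')]\times[\psi(y),\psi(y')]$, and map regions cell by cell. This preserves disjointness, inclusion, and being a $c$-region. In particular, rounding all coordinates down turns a packing of items in an $a\times b$ rectangle into one in a $\lfloor a\rfloor\times\lfloor b\rfloor$ rectangle.

**Lemma 3** (from [AW13]). An $O(1)$-stabbed family of disjoint rectangles with profits has an $O(1)$-separable subfamily with at least a $1-\varepsilon$ fraction of the profit.

*Proof.* The algorithm GEO-DP of [AW13], with parameter $K$, recursively partitions a square. Each step splits a rectilinear polygon with at most $K$ edges into at most $K$ such polygons, and each final polygon contributes at most one input rectangle contained in it. It is proved there that, if every input rectangle has a side of at least $\delta$ times the side of the square, then a constant $K=K(\varepsilon,\delta)$ gives a $(1+\varepsilon)$-approximate maximum weight independent set.

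Stretch the axes so that a tiny neighbourhood of each stabbing line becomes a constant fraction of a square, and so that all coordinates are integers. The theorem then applies with constant $\delta$. Make its recursion tree binary by using unions of sibling polygons, which are $K^2$-regions. Then undo the stretching. ∎

**Lemma 4.** Let $c$ be a constant. Suppose we are given a set $D$ of coordinates, $t$ rectangles called boxes, some items, and an integer $k$. Consider the packings of all boxes and at most $k$ items that are $c$-separable by regions with coordinates in $D$. If one exists, then in time $2^{O(k+t)}(n|D|)^{O(1)}$ we can find a packing of all boxes and at most $k$ items that is at least as profitable as each of them.

*Proof.* Guess the number of items used and, by (F3), a colouring that is injective on them. A state consists of a $c$-region, a set of boxes and a set of colours. It asks for a most profitable packing in the region of these boxes and one item of each of these colours.

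A state with a single box or colour is solved directly. For any other state, try all pairs of disjoint $c$-regions inside its region and all divisions of its boxes and colours into two non-empty parts. There are $|D|^{O(1)}$ regions. Induction along the separating tree proves correctness. ∎

## 3. Two tools for sliced rectangles

For a family $F$ of rectangles, let $F(w)$ be the total height of its members of width at least $w$. A family $S$ **covers $F$ with defect $\lambda$** if $F(w)\le S(w)+\lambda$ for all $w>0$.

This property survives cutting members of $S$ horizontally into *slices*, translating them, and merging slices of equal width. Deleting slices increases the defect by at most their total height.

**Lemma 5.**

(a) Suppose $F$ has total height at most $q\lambda$, where $q$ is an integer. By slicing, deleting and narrowing its members, we can obtain a family that covers $F$ with defect $\lambda$ and has at most $q$ distinct widths, all occurring in $F$.

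(b) Suppose $m$ rectangles cover $F$ with defect $\lambda$. Then the members of $F$ can be stacked, one above another, inside these rectangles, except for a subfamily of total height at most $\lambda$ and at most $m$ further members.

*Proof.* (a) Order $F$ by non-increasing width and slice it into consecutive groups of height $\lambda$, the last possibly smaller. Narrow each group to the largest width in the next group, and delete the last group. Each original group except the first is covered by the narrowed group before it.

(b) Order both families by non-increasing width. Lay their heights out on a line, starting at $-\lambda$ for $F$ and at $0$ for the rectangles. Omit the members inside $[-\lambda,0]$ and those whose interior contains the starting point of a rectangle. Every other member lies alongside a single rectangle. If the member has width $w$, it ends by $F(w)-\lambda\le S(w)$, so that rectangle has width at least $w$. ∎

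**Lemma 6 (sweep).** Let a $c$-region $R$ contain disjoint rectangles called *bars* and *posts*. Suppose every bar meets a vertical grid line and the bars have at most $q$ distinct widths. Let $\eta>0$.

There are a bound $C=C(c,q,\eta)$ and a set $E\subset\mathbb R$, independent of the posts, that is a union of at most $C$ closed intervals and occupies at most an $\eta$ fraction of each grid column. If no post meets $E\times\mathbb R$, the following two steps are possible.

1. We can translate bars and posts horizontally, keeping them disjoint in $R$ and keeping each post in its column. Afterwards there is a set $X$ of at most $C$ vertical lines, including the vertical grid lines, that contains the vertical sides of all bars and meets no post. Thus each post lies in a *gap*: a maximal bar-free rectangle in $R$ spanning two consecutive lines of $X$.
2. Choose any $m$ gaps and remove the posts in all other gaps. We can then slice the bars and move the slices vertically within their rows of $R$, avoiding the chosen gaps, so that they merge into a number of rectangles bounded in terms of $c$, $C$ and $m$.

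*Proof.* Process the columns $[u,v)$ from left to right. Let $Y$ consist of $u$ and the right ends in $[u,v)$ of the bars that start left of $u$, in their new positions. Put $s=\eta(v-u)/|Y|$, and add to $E$ the intervals $[y,y+s]\cap[u,v]$ for $y\in Y$.

Move every post of the column left by $s$. Move every bar starting in the column left, until its left end first lies in $Y\cup(u+s\mathbb Z)$. A bar moves by at most $s$.

No left end passes a point of $Y$. So the moved objects stay in $R$ and do not hit objects that start in earlier columns. A bar starting in this column extends beyond $v$ before the move, so no moved object lies to its right at a common level. Posts move at least as far as any other object. Hence the moved objects remain disjoint.

The bars starting in this column now have at most $|Y|(1+1/\eta)+1$ distinct left ends, and at most $q$ times as many right ends. By induction, all these numbers are bounded. Let $X$ consist of the vertical grid lines and the lines through all bar ends. Finally, add to $E$ the points $x+s$, for every abscissa $x$ of $X$ and every shift $s$ used. Then no moved post meets $X$. This proves step 1.

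For step 2, cut $R$ into bands along the horizontal grid lines and the lines through the tops and bottoms of the chosen gaps. The *pattern* of a level is the set of $x$-ranges of the bars at that level. There are at most $2^{C^2}$ patterns. In each band, permute the levels so that equal patterns are consecutive. ∎

## 4. Making the packing stabbed

A *horizontal shelf of length $a$* is a rectangle of width $a$ that holds a non-empty set of items side by side, each of width at most $\varepsilon a$. Its height is that of its tallest item, and its profit is the total profit of its items. *Vertical shelves* are defined symmetrically. A **piece** is an item or a shelf.

**Lemma 7.** There is a constant $m$ with the following property. Suppose items of width at most $\varepsilon\omega/m$ are packed in a rectangle of width $\omega$. Then a $1-O(\varepsilon)$ fraction of their profit can be repacked in this rectangle in horizontal shelves of length $a=\omega/m$.

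*Proof.* Order the items by non-increasing height. Cut them into consecutive groups $G_1,G_2,\dots$ of total width in $[a,(1+\varepsilon)a]$, the last possibly narrower. Let $h_j$ be the largest height in $G_j$. Regard the $h_j$ as bin packing sizes, with the height of the rectangle as the capacity.

On each vertical line, replace every item of $G_j$ by the size $h_{j+1}$, ignoring the last group. This gives a configuration. Weighting lines by $dx/a$ gives a fractional packing of $h_2,h_3,\dots$ into $m$ bins. By (F2), for large $m$ all the $h_j$ fit into $(1+\varepsilon)m$ bins.

Keep the $m$ most profitable bins and use them as columns of width $a$. In each group, drop items of least profit per width until its width is at most $a$. Both steps lose an $O(\varepsilon)$ fraction. ∎

The next lemma gathers small items into rectangles to which Lemma 7 applies. Items that are *set aside* will be packed again later, so we bound their area and not their profit.

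**Lemma 8.** Let $0<\delta,\gamma,\eta<1$, with $\gamma\le\delta/3$ and $1/\gamma$ an integer. There are $C,\omega,\mu_0>0$, depending only on $\delta,\gamma,\eta,\varepsilon$, such that the following holds for all $\mu\le\mu_0$. Let the unit square contain disjoint rectangles, each assigned one of three kinds:

* *small*: both sides are at most $\mu$;
* *flat*: the width is at least $\delta$ and the height is at most $\mu$;
* *blocker*: the height is at least $\delta$, or the rectangle touches the top or bottom of the square.

We can delete small and flat rectangles carrying at most a $2\varepsilon$ fraction of their total profit, set aside small rectangles of total area at most $\eta$, move flat rectangles, and repack some small rectangles into *bins*, which are new rectangles of width $\omega$. Everything else stays in place. The result is a packing in the square, and:

(a) every point of a small rectangle left in place is within horizontal distance $\gamma$ of a blocker;

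(b) the small rectangles left in place lie in a union of at most $C$ rectangles that meet no flat rectangle and no bin.

*Proof.* Put
$$\xi=\min(\varepsilon/4,\ \eta\gamma/15),\qquad q=\lceil 1/(\delta\xi)\rceil,\qquad \phi=\xi/(q+1)^{1/\delta}.$$
Note that $\phi<\delta$. We choose $\mu_0$ last, small enough for all estimates below.

**Step 1: zones.** Cut the square into columns of width $\gamma$. A column is *blocked* at level $y$ if it contains a point of a blocker at that level. For column $j$, let $l_j(y)$ and $r_j(y)$ be the least and greatest abscissa of such a point. If there is none, their values are $+\infty$ and $-\infty$.

In a horizontal slab of height at most $\delta$, every blocker meeting the slab reaches its top or bottom. So within the slab, $r_j$ is the maximum of a non-increasing and a non-decreasing function, and it has at most two monotone parts. The same conclusion holds for $l_j$.

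We can therefore cut the square into a bounded number of horizontal *bands* with the following property. In each band, each column is either never blocked, or always blocked with $l_j$ and $r_j$ monotone and varying by at most $\phi$.

Consider a band and a maximal sequence of unblocked columns. Let $r$ be the function $r_j$ of the next column to the left, or $0$ if there is none. Let $l$ be the function $l_j$ of the next column to the right, or $1$ if there is none. The *zone* is the set $\{(x,y): r(y)\le x\le l(y)\}$ in the band. No blocker meets it.

Put $a=\sup r$ and $b=\inf l$. The *core* of the zone is the part of the band with $x$-range $[a,b]$. Its *fringes* are the parts with $x$-ranges $[a-\phi,a]$ and $[b,b+\phi]$. The heights of all zones sum to at most $1/\gamma$. Every flat rectangle spans a whole column, so its part in any band lies in one zone.

Set aside the small rectangles that meet a band boundary or a fringe, or that lie in a band of height less than $\sqrt\mu$. Their area is at most $2\phi/\gamma+O(\sqrt\mu)\le3\xi/\gamma$.

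The other small rectangles outside the cores stay in place. They lie in blocked columns, which gives (a). All flat rectangles and bins will stay within the zones, so the bands with their cores and fringes removed give (b). It remains to treat the zones of height $\theta\ge\sqrt\mu$.

**Step 2: a reserve and the loose intervals.** Cut each such zone into $1/\varepsilon$ strips of equal height. Choose one at random, and delete the small and flat rectangles meeting it. A rectangle meets at most two strips in total, so some choice loses at most a $2\varepsilon$ fraction of the profit. The emptied part of the core is the *reserve*. It has size $(b-a)\times\varepsilon\theta$.

A level outside the reserve is *loose* if the flat rectangles of the zone at that level have total width at most $b-a$. Otherwise it is *tight*. At a tight level the small rectangles have total width at most $2\phi$.

Set aside the small rectangles of the core that meet a tight level. If one of them enters a maximal interval of loose levels, it crosses an end of that interval into tight levels. So their total width at every level is at most $4\phi$, and their area is at most $4\xi\theta$.

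**Step 3: one maximal loose interval $I$.** Rescale vertically so that $I$ has height $1$. We will put its small rectangles into bins, setting aside area at most $8\xi$ and ejecting flat rectangles of total height at most $4\xi$.

*Separating the heights.* Fix a sequence $1>\delta_1>\delta_2>\cdots$ that decreases fast enough for condition $(*)$ below. The flat rectangles within $I$ have total height at most $1/\delta$, and the small ones have total area at most $1$. So for some $i\le2q$, among the rectangles within $I$ with height in $(\delta_{i+1},\delta_i)$, the flat ones have total height at most $\xi$ and the small ones have total area at most $\xi$. Eject the former and set aside the latter. Write $\delta'=\delta_i$ and $\mu'=\delta_{i+1}$.

Call a flat rectangle meeting $I$ *fixed* if it leaves $I$ or has height at least $\delta'$. There are at most $2/\delta+1/(\delta\delta')$ of these, and they will not move. Let $F$ be the family of the other flat rectangles in $I$. Their heights are at most $\mu'$. By Lemma 5(a), replace $F$ by slices that cover it with defect $\xi$ and have at most $q$ widths, all at least $\delta$.

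*Straightening the sides.* Let $\Sigma$ be the set of sums of at most $1/\delta$ slice widths, including $0$. Then $|\Sigma|\phi\le\xi$. Set aside the small rectangles that meet a vertical strip with $x$-range $[a+\sigma-\phi,a+\sigma]$ or $[b-\sigma,b-\sigma+\phi]$ for some $\sigma\in\Sigma$. Their area is at most $3\xi$.

Call the remaining small rectangles and the fixed ones *rigid*. The *prefix* of a level consists of the slices to the left of all rigid rectangles at that level. Let $\sigma$ be its total width. There are three cases.

* The level has no rigid rectangle. Then $\sigma\le b-a$, because the level is loose. Place the prefix in $[a,a+\sigma]$.
* The leftmost rigid rectangle is small. Its left end is at least $a-\phi+\sigma$, and hence at least $a+\sigma$. Again place the prefix in $[a,a+\sigma]$.
* The leftmost rigid rectangle is a fixed rectangle $T$. Let $J_T$ be the set of levels where this happens. Assume $r$ is non-decreasing; otherwise exchange up and down. For a small $\zeta$, delete the prefixes in the lowest part of $J_T$ of measure $\zeta$, or all of them if $J_T$ is smaller. Shift the other prefixes down along $J_T$ by measure $\zeta$.

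Cut $I$ into intervals of length $\zeta$, and let $\tilde r$ equal the supremum of $r$ on each interval. In the third case every surviving prefix moves down by at least $\zeta$, so it now lies between $\tilde r$ and $T$.

At the levels that have a rigid rectangle, treat the right side symmetrically, obtaining $\tilde l$. Slices between two rigid rectangles already lie in the core. Choose $\zeta$ in terms of $\delta',\delta,\xi$ so that the deleted slices have total height at most $\xi$.

All slices and small rectangles now lie in the region $R$ between $\tilde r$ and $\tilde l$, with the fixed rectangles removed. This region lies in the zone. Its complexity is bounded independently of $\mu'$ and $\mu$.

*Repacking.* Add the column boundaries to the grid of $R$. Apply Lemma 6 with parameter $\xi$, using the slices as bars and the small rectangles as posts. First set aside the posts meeting $E\times\mathbb R$. Their area is at most $2\xi$.

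In step 2 of that lemma, choose the gaps of height at least $\delta'$. The posts removed from the other gaps have height at most $\mu'$. Afterwards $R$ is partitioned into at most $m$ rectangles: chosen gaps, merged bars, and empty rectangles. Here $m$ is independent of $\mu'$ and $\mu$, so we may require
$$m\mu'\le\xi/2.\tag{$*$}$$

The empty rectangles have at least the area of the removed posts. By (F1) they can take these posts, except for area $m(\mu+\mu')\le\xi$, which we set aside. The merged bars cover $F$ with defect $2\xi$. By Lemma 5(b) they can take $F$, except for total height $2\xi+m\mu'\le3\xi$, which we eject.

The small rectangles now lie in at most $m$ disjoint rectangles that contain nothing else. Cut each of these, from the left, into bins of width $\omega$. Set aside the small rectangles not contained in a bin. Their area is at most $m\omega+2\mu/\omega$. This is at most $\xi$ if $\omega$, and then $\mu$, is small enough for all $i\le2q$. The totals are as promised.

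**Step 4: accounting.** Return to the original scale. The flat rectangles ejected from a zone have total height at most $4\xi\theta\le\varepsilon\theta$. They lay on loose levels, so their widths are at most $b-a$. Stack them in the reserve. The total area set aside is at most $(3+4+8)\xi/\gamma\le\eta$. ∎

**Proposition 9.** Every packing of profit $P$ has a subset of items of profit $(1-O(\varepsilon))P$ that can be arranged as an $O(1)$-stabbed packing of pieces, with only $O(1)$ distinct shelf lengths.

*Proof.* **Spare boxes.** Start with the grid formed by the sides of the knapsack. For a grid with $g$ cells put $\beta=\varepsilon/g$. An item is *aligned* if it is a union of cells. It is *bulky* if it is not aligned and its intersection with some cell exceeds a $\beta$ fraction of that cell in both dimensions.

There are at most $g/\beta^2$ bulky items. Refine the grid by the lines through their sides, and repeat. No item is bulky twice, so in one of the first $1/\varepsilon$ grids the bulky items have profit at most $\varepsilon P$. Fix this grid and delete them.

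Call a cell *free* if no aligned item covers it. In each free cell, choose at random one of the $1/\beta$ diagonal subrectangles of relative size $\beta\times\beta$. This is its *spare box*. Delete the items meeting a spare box. Each item is deleted with probability at most $2\beta g=2\varepsilon$, so some choice loses at most $2\varepsilon P$.

**A gap in the sizes.** Consider the ratios of an item's width to the column widths, and of its height to the row heights. Each item has at most $2g$ ratios. Take a rapidly decreasing sequence of $2g/\varepsilon+1$ constants starting at $\beta$. For some consecutive terms $\delta>\mu$, the items with a ratio in $(\mu,\delta)$ have profit at most $\varepsilon P$. Delete them. The sequence is chosen so that $\mu$ is as small in terms of $\delta$ and $g$ as we need below.

An item is *$Q$-small* if it lies in the free cell $Q$ and is at most $\mu$ times $Q$ in both dimensions. The items that are $Q$-small for no $Q$ are stabbed by the grid together with the lines that cut every row and column into $\lceil2/\delta\rceil$ equal parts. So it remains to deal with the $Q$-small items.

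**Two passes.** Put $\eta=\beta^2/(16g^2)$. For each horizontal run $Z$ of free cells, let $Q_Z$ be its widest cell, and scale $Z$ to the unit square. An item inside $Z$ of relative height at most $\mu$ is declared small if its width is at most $\mu$ times that of $Q_Z$. Otherwise it is declared flat, and its relative width is then at least $\delta/g$.

All other objects meeting $Z$, including spare boxes, are blockers after clipping to $Z$. Indeed, an object can leave $Z$ only through its top or bottom. Apply Lemma 8 with parameters $\delta/g$, $1/\lceil3g/\delta\rceil$ and $\eta$. Let $C,\omega$ be its constants.

Next do the same for each vertical run $Z'$ of free cells, with the axes exchanged and with $Q_{Z'}$ the tallest cell. A first-pass bin meeting $Z'$ has width at least $\omega$ times that of $Z'$, so we may treat it as a blocker. Use the parameters $\min(\delta/g,\omega)$, $\gamma'$ and $\eta$, where $\gamma'$ is chosen below. In either pass, the items set aside from a run $Z$ are assigned to $Q_Z$.

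**The remaining $Q$-small items.** Let $Q$ lie in the horizontal run $Z$ and the vertical run $Z'$. A $Q$-small item that remains outside the bins was declared small, and left in place, in both passes.

If the width of $Q$ is at most $\sqrt\mu$ times that of $Q_Z$, these items have area at most $\sqrt\mu\operatorname{area}(Q_Z)$. Set them aside and assign them to $Q_Z$.

Otherwise, let $p$ be a generic point of such an item. By (b) for the first pass, $p$ lies in one of $C$ rectangles $T\subseteq Z$ that meet no flat rectangle or bin of that pass. By (a) for the second pass, a second-pass blocker $B$ lies within vertical distance $d=\gamma'\operatorname{height}(Z')$ of $p$.

Suppose $p$ is farther than $d$ from the top and bottom of $T$, and farther than $\mu\operatorname{width}(Q)$ from the vertical sides of $Q$. Then $B$ meets $T$ and has width greater than $\mu\operatorname{width}(Q)$. Since $B$ did not move in the second pass, it is neither a bin nor a flat rectangle of the first pass.

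If $B$ is an item, the size gap gives
$$\operatorname{width}(B)\ge\delta\operatorname{width}(Q)>\mu\operatorname{width}(Q_Z),$$
and hence $\operatorname{width}(B)\ge\delta\operatorname{width}(Q_Z)$. So $B$ is a spare box, or a first-pass blocker of relative width at least $\delta/g$ in $Z$. The number of such objects is bounded in terms of $\delta$ and $g$, and $p$ is within $d$ of the top or bottom of one of them.

Thus $p$ is always within $\mu\operatorname{width}(Q)$ of a vertical side of $Q$, or within $d$ of one of $C'$ horizontal lines. Here $C'$ is independent of $\gamma'$ and $\mu$. The remaining $Q$-small items therefore have area at most $(2\mu+2C'\gamma')\operatorname{area}(Z')$. Choose $\gamma'$, and then $\mu$, so that this is at most $\eta\operatorname{area}(Z')$. Set these items aside and assign them to $Q_{Z'}$.

**Conclusion.** The items assigned to a cell are at most $\mu$ times that cell in both dimensions. They occupy at most a $4g^2\eta=\beta^2/4$ fraction of its area. By (F1) they fit in its spare box.

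Apply Lemma 7 to all bins and spare boxes, with the axes exchanged for second-pass bins. There are $O(1)$ shelf lengths. Each shelf has length at least a constant fraction of the corresponding side of its run or cell. So $O(1)$ further lines stab all shelves. ∎

## 5. Logarithmically many boxes suffice

A *horizontal stack* is a rectangle holding pieces one above another. For a horizontal stack or run, *length* means width and *thickness* means height. The vertical notions are symmetric.

**Lemma 10.** Let a $c$-region $R$ contain disjoint pieces, each meeting a grid line, and let $\eta>0$. For some $C=C(c,\eta)$, the pieces can be divided into:

* at most $C$ discarded pieces;
* pieces packed in at most $C$ disjoint stacks in $R$;
* a *leftover* for each run, which forms a stack of the same direction as the run, at most as long as the run and at most $2\eta$ times as thick.

*Proof.* Discard the at most $c^2$ pieces that meet both a vertical and a horizontal grid line. Any other piece meeting a vertical grid line lies in a horizontal run. In a run of thickness $\theta$ these pieces have total height at most $c\theta$.

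Apply Lemma 5(a) in each horizontal run, with defect $\eta\theta$. Position each narrowed slice inside the original one so that it still meets a vertical grid line. These slices are the bars. Symmetrically, turn the remaining pieces into vertical slices in the vertical runs. These are the posts.

Apply Lemma 6 with parameter $\eta/c$, after cutting out the parts of the posts that lie in $E\times\mathbb R$. A vertical line meets at most $c$ posts. So the defect in a vertical run of thickness $\theta$ grows to at most $2\eta\theta$.

Choose all gaps that contain a post. Each meets a horizontal grid line, so their number is bounded. The bars then merge into boundedly many rectangles.

In each chosen gap, push the posts to the bottom along every vertical line. Each line meets at most $c$ posts, and the posts have boundedly many heights. Sorting the vertical lines by pattern therefore merges the posts into boundedly many rectangles.

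Every slice has stayed in its run. Apply Lemma 5(b) to each run. ∎

Put $L=\lceil\log_2(2nN)\rceil$. Given a threshold $\pi$, an item is *light* if its profit is at most $\pi$, and *heavy* otherwise.

**Proposition 11.** There are an integer $m$ and a power of two $\pi$ (possibly less than $1$) with
$$L\le m=O(L),\qquad m\pi\le\varepsilon^2\,\mathrm{OPT},\qquad \mathrm{OPT}=O(L\pi),$$
and an $O(1)$-separable family of at most $m$ boxes that hold items of profit $(1-O(\varepsilon))\mathrm{OPT}$. Each box is one of the following:

* a single heavy item;
* a non-empty stack of light items;
* a non-empty *area box* of size $a\times b$, holding light items of size at most $\varepsilon a\times\varepsilon b$.

Moreover, there is a set of $O(1)$ numbers that contains a side length of every area box.

*Proof.* Apply Proposition 9 and Lemma 3 to an optimal packing. We obtain a packing of pieces that is $c_0$-stabbed and $c_0$-separable, for a constant $c_0$. Put
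$$c=3c_0,\qquad r=2c^2,\qquad s=r+r/\varepsilon,\qquad \eta=1/(4s).$$
Let $\kappa<1$ be a constant power of two, chosen at the end. Let $\tau_0$ be the largest power of two not exceeding $\varepsilon\,\mathrm{OPT}/(2rsL)$.

For some $\tau=\tau_0\kappa^j$ with $0\le j<1/\varepsilon$, the pieces and the packed items with profit in $(\kappa\tau,\tau]$ have total profit at most $2\varepsilon\,\mathrm{OPT}$. Delete these pieces; the items are dealt with below. Put $\pi=\kappa\tau$ and $M=\mathrm{OPT}/\tau$. Then $L\le M=O(L)$ and $\mathrm{OPT}=O(L\pi)$.

**Clusters.** Call a node of the separating tree *big* if the pieces below it have profit greater than $\tau$. We may assume the root is big. There are at most $M$ minimal big nodes, and at most $M$ nodes with two big children. The other big nodes form at most $2M$ paths.

Cut each path greedily into segments. The subtrees hanging off a segment should have total profit at most $2\tau$, and more than $\tau$ unless the segment is the last of its path. This gives at most $3M$ segments.

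The pieces hanging off a segment form a *cluster*. Its region is $R_t\setminus R_{t'}$, where $t$ is the top node of the segment, $t'$ is the big child of its bottom node, and $R_t,R_{t'}$ are their regions. A minimal big node is either a single *big piece*, or has profit at most $2\tau$ and forms a cluster with its own region.

So there are at most $4M$ clusters and big pieces. Each cluster has profit at most $2\tau$, and each of its pieces has profit at most $\pi$. The cluster regions and big pieces form a $2c_0$-separable family: replace each segment by one node with children $R_t\setminus R_{t'}$ and $R_{t'}$.

Add the stabbing lines to the grid of every cluster region, and apply Lemma 10 with $c$ and $\eta$.

**Storing the leftovers.** Give the runs of each cluster distinct numbers from $\{1,\dots,r\}$, odd for horizontal runs and even for vertical runs. Consider only runs with a non-empty leftover. Their thicknesses lie in $[1,N]$.

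Classify these runs by their number and by the integer $e$ for which the thickness lies in $[2^e,2^{e+1})$. There are at most $rL$ classes. Sort each class by non-increasing length, and cut it into consecutive groups of $s$ runs, the last possibly smaller. Discard the leftovers of the first group of every class. This loses at most $rL\cdot s\cdot2\tau\le\varepsilon\,\mathrm{OPT}$.

A full group involves $s$ distinct clusters. Call the $r$ least profitable of them its *candidates*. A cluster belongs to at most $r$ groups. By Hall's theorem we can therefore choose a different candidate for every full group.

A candidate has at most a $1/(s-r)=\varepsilon/r$ fraction of the total profit of the clusters in its group. Hence the chosen clusters have total profit at most $\varepsilon\,\mathrm{OPT}$. Discard their pieces.

Each full group now contains an empty run, namely the one in its chosen cluster. These runs lie in different cluster regions. Such a run is at least as long as every run in the next group of its class. Its thickness is at least $2^e$, while the leftovers of the next group have total thickness at most
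$$s\cdot2\eta\cdot2^{e+1}=2^e.$$
So it holds them all, as one stack. Every leftover has now been packed or discarded, and every cluster region contains $O(1)$ stacks.

**Dissolving the shelves.** Consider a horizontal stack; vertical stacks are symmetric. A vertical shelf in it already consists of items one above another, so replace it by its items.

Reorder the stack so that horizontal shelves of the same length $a$ are consecutive. They fill an $a\times b$ rectangle. Discard the at most $1/\varepsilon$ shelves in it that are higher than $\varepsilon b$. The rectangle becomes an area box. The individual items of the stack form one smaller stack.

If a big piece is a shelf, delete its items with profit in $(\pi,\tau]$. Reorder the rest into one stack of light items followed by single heavy items. In total, at most $M$ packed items have profit above $\tau$.

The boxes are $O(1)$-separable, because each cluster region contains boundedly many of them and each big piece is divided by parallel cuts.

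The number of boxes is at most $m=\lceil C_1M\rceil$, for a constant $C_1\ge1$ independent of $\kappa$. We may assume that $m$ also bounds the number of pieces discarded in Lemma 10 and from area boxes. Choose $\kappa\le\varepsilon^2/(2C_1)$. Then $m\pi\le\varepsilon^2\mathrm{OPT}$, which also bounds the profit of those pieces. ∎

## 6. Proof of Theorem 1

OPT lies between the largest item profit and $n$ times that profit. So there are $O(L)$ choices for each of $m$ and $\pi$, and we try them all. Ignore the light items of profit less than $\pi/n$. This loses at most $\pi$.

For a list $\mathcal B$ of stacks and area boxes, let $\mathrm{LP}(\mathcal B)$ be the following linear program. It assigns light items fractionally, in allowed orientations, to boxes. Each item is used at most once in total, and the profit is maximized.

* A horizontal stack accepts items no wider than its length. Their total height must be at most its thickness. Vertical stacks are symmetric.
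* An $a\times b$ area box accepts items of size at most $2\varepsilon a\times2\varepsilon b$. Their total area must be at most $(1-2\varepsilon)^2ab$.

By (F1), every integral solution can be packed into the boxes.

At a vertex of the LP, the number of positive variables is at most $|\mathcal B|$ plus the number of fully assigned items. So at most $|\mathcal B|$ items have a fractional variable. Dropping them loses at most $|\mathcal B|\pi$.

**Lemma 12.** In time $2^{O(L)}$ we can generate lists $\mathcal B$, each with at most $9m/\varepsilon$ boxes, such that one of them has both of these properties:

* Its boxes and the heavy items of Proposition 11 have an $O(1)$-separable packing.
* $\mathrm{LP}(\mathcal B)$ has value at least the profit of the light items of Proposition 11, minus $O(\varepsilon)\mathrm{OPT}$.

*Proof.* Start from the boxes and the assignment of Proposition 11. We only shrink boxes and divide them by parallel cuts, so separability is preserved. We use repeatedly that there are only $2^{O(L)}$ sequences of $O(L)$ non-negative integers with sum $O(L)$.

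**Area boxes.** Round their sides down to powers of $1+\varepsilon$. After scaling by $1-O(\varepsilon)$, the assignment is feasible for the LP. Guess the $O(1)$ rounded values that supply one side of each area box. Then only $O(L)$ shapes are possible, and we guess the number of boxes of each shape.

**Lengths of stacks.** An *entry* consists of a light item, an orientation and a stack direction. It has a profit $p$, a length, and a thickness $t$. Its *class* consists of its direction and the number $d=\lceil\log_{1+\varepsilon}(t/p)\rceil$. There are $O(L)$ classes.

For the analysis, round each $t$ up to $p(1+\varepsilon)^d$ and scale the solution by $1/(1+\varepsilon)$. Order each class by non-decreasing length. Among all feasible solutions of the same value, take one that minimizes the sum, over all entries, of the assigned profit times the position in the class.

If an entry is used, then the item of every earlier entry in its class is fully assigned. Otherwise we could move a little profit to the earlier entry, in the same stack and using the same thickness.

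For each class $K$, let $P_K$ be the total profit of the entries before its last used entry, or $0$ if none is used. An item has at most four entries, so $\sum_KP_K\le4\,\mathrm{OPT}$. Guess the integers $z_K=\lceil P_K/\pi\rceil$. Their sum is $O(L)$.

Let $U$ be the set of entries that are preceded in their class $K$ by profit at most $z_K\pi$. This set is known, contains all used entries, and has profit $O(L\pi)$.

Scanning $U$ by length, choose $O(L)$ *marks*, including $0$, such that the entries with length strictly between two consecutive marks, or above the last mark, have profit at most $\pi$. Shorten every stack to the largest mark not exceeding its length. This loses at most $\pi$ per stack, and at most $m\pi$ in total.

**Thicknesses of stacks.** Treat each direction separately. Order its stacks by non-increasing length, and let $T_j$ be the total thickness of the first $j$. Then $1\le T_j\le mN$. Identify stack $j$ with the interval $[T_{j-1},T_j]$, where $T_0=0$.

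Cover these intervals by the blocks $[0,1],[1,2],[2,4],\dots$. If block $e$ has $m_e$ of the points $T_j$ in its interior, cut it into $(m_e+1)/\varepsilon$ equal units. There are at most $4m/\varepsilon$ units in total. Keep the units that lie within the interval of one stack, and make each a new stack of the same length.

The units with some $T_j$ in their interior occupy at most an $\varepsilon$ fraction of each block. Hence, for every $j$, the kept units in $[0,T_j]$ have total thickness at least $(1-2\varepsilon)T_j$.

Scale the solution by $1-2\varepsilon$ and fill the new stacks in order. The contents of old stack $j$ go into units of the first $j$ old stacks, which are long enough.

The new stacks are determined by the numbers $m_e$, the set of kept units, and a non-increasing sequence of marks. There are $2^{O(L)}$ possibilities. ∎

**The algorithm.** For each list $\mathcal B$, do the following.

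1. Find an optimal vertex of $\mathrm{LP}(\mathcal B)$, drop the fractional items, and pack the rest into the boxes.
2. Round the sides of the boxes down to integers. Their items still fit. Boxes with a side equal to zero are empty and are omitted.
3. Apply Lemma 4 to these boxes and all heavy items, with $k=m$ and $D=\{0,\dots,N\}$.

Return the best packing found. No item is used twice, since no item is both light and heavy.

For the list given by Lemma 12, step 1 loses at most $9m\pi/\varepsilon\le9\varepsilon\,\mathrm{OPT}$. Rounding down all coordinates of the separable packing in Lemma 12 shows that step 3 succeeds, and that it collects at least the heavy profit of Proposition 11. The total profit is therefore $(1-O(\varepsilon))\mathrm{OPT}$.

The running time is $2^{O(L)}(nN)^{O(1)}=(nN)^{O(1)}$. This proves Theorem 1. ∎

## 7. Proof of Theorem 2

We replace $\{0,\dots,N\}$ by a set of $(n\log N)^{O(1)}$ coordinates.

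**Lemma 13.** Let $c$ be a constant. Consider at most $n$ intervals of positive length in $[0,W]$, with profits, each called *pinned* or *free*. Suppose every pinned interval has one of $c$ given points in its interior, and every point is interior to at most $c$ free intervals. For $t>0$, let $s(t)$ be the largest power of two not exceeding $t/(2n)^{c+1}$.

After deleting at most a $2\varepsilon$ fraction of the profit, there is a non-decreasing map $\varphi:[0,W]\to[0,W]$ such that:

* $\varphi(v)-\varphi(u)\ge v-u$ for every remaining interval $[u,v]$;
* every value of $\varphi$ is a sum of $O(1)$ interval lengths and one term $j\,s(t)$, where $t$ is an interval length and $0\le j\le(2n)^{c+3}$ is an integer.

*Proof.* Order the free intervals by inclusion, breaking ties between identical intervals by index. The *rank* of a free interval is the largest size of a nested family in which it is the top member. Ranks are at most $c$. Give the pinned intervals rank $c+1$.

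Free intervals of equal rank are not nested, so their left ends and right ends appear in the same order. If a free interval overlaps a free interval $J$ and has rank at least that of $J$, it contains the points just inside one end of $J$. So there are at most $2c$ such intervals, including $J$.

The endpoints of all intervals cut $[0,W]$ into *atoms*. In each free interval $I$, fix an atom $z(I)$ of length at least $|I|/(2n)$.

Activate each free interval independently with probability $\rho=\varepsilon/(2c)$. Choose a constant integer $h$ with $2(1-\rho)^h\le\varepsilon$. Delete a free interval $J$ in either of two cases:

1. $J$ contains $z(I)$ for an active $I$ whose rank is at least that of $J$.
2. Among the intervals that have the rank of $J$ and are at least as long as $J$, the $h$ nearest on one side of $J$ exist and are all inactive.

Each case has probability at most $\varepsilon$. Fix an outcome that loses at most a $2\varepsilon$ fraction of the profit. A *chain* is a set of disjoint remaining intervals. Put $g=(c+1)(2h+1)^c$.

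**Claim.** If a chain has more than $g$ members of length at least $t$, then its total length is at most $W-t/(2n)^c$.

To prove this, put $t_i=t/(2n)^{i-1}$. Call a member of rank $i$ *counted* if its length is at least $t_i$. Let $n_i$ be the number of counted members of rank $i$. Then $n_{c+1}\le c$. For some $i\le c$ we have
$$n_i>2h\Bigl(1+\sum_{j>i}n_j\Bigr),$$
since otherwise $1+\sum_in_i\le g$. So there are $2h+1$ counted members of rank $i$ with no counted member of higher rank between them.

The shortest of these has $h$ of the others on one side, and it survived case 2. Hence there is an active interval $I$ of rank $i$ and length at least $t_i$ within the span of these $2h+1$ members. Its atom $z(I)$ has length at least $t_{i+1}$.

No member of the chain contains $z(I)$. A member of rank at most $i$ would have been deleted in case 1. A member of higher rank would be counted, and would lie between two of the $2h+1$ members. So $z(I)$ is uncovered, which proves the claim.

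Now define the *value* of a chain. If it has at most $g$ members, its value is its total length. Otherwise let $t$ be its $(g+1)$-st largest length. Keep the $g$ largest lengths exact, round each other length up to a multiple of $s(t)$, and take the sum. Rounding adds at most $n\,s(t)$, so by the claim every value is at most $W$.

Adding an interval $I$ to a chain increases its value by at least $|I|$. Indeed, rounded members stay rounded, and the new rounding unit is a multiple of the old one.

Let $\varphi(x)$ be the largest value of a chain contained in $[0,x]$. This map has both required properties. ∎

**Proof of Theorem 2.** Apply Proposition 9 and Lemma 3 to a best packing of at most $k$ items.

Round the length of every shelf down to a power $a$ of $1+\varepsilon$. Place the shorter shelf inside the old one so that it still meets its stabbing line. Drop items of least profit per extent along the shelf until the rest occupy length at most $(1-\varepsilon)a$. This loses an $O(\varepsilon)$ fraction. Each remaining item can then be given its own slot in the shelf, with extent a multiple of $\varepsilon a/n$. All side lengths of pieces now belong to a known set of $O(n+\log N)$ numbers.

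Apply Lemma 13 to the projections of the pieces on the $x$-axis. The pieces that meet a vertical stabbing line give the pinned intervals. Every other piece meets one of $O(1)$ horizontal lines, so these pieces satisfy the condition on free intervals. Do the same for the $y$-axis.

Apply the two resulting monotone maps to the pieces and to the regions of the separating tree. Each remaining piece fits in its image, and we place it at the lower left corner. Then separate the slots of each shelf by parallel cuts.

We obtain an $O(1)$-separable packing of at most $k$ items with profit $(1-O(\varepsilon))\mathrm{OPT}_k$. Each coordinate of its regions is a value of the form given in Lemma 13, plus possibly a multiple of $\varepsilon a/n$ that is at most $a$, where $a$ is one of $O(\log N)$ powers of $1+\varepsilon$.

All numbers of this form make up a computable set $D$ of size $(n\log N)^{O(1)}$, and they have polynomial bit length. Lemma 4, with no boxes, finds a packing that is at least as profitable in time $2^{O(k)}(n\log N)^{O(1)}$. ∎
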